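# The Nagell–Ljunggren equation with composite n

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that (7⁴−1)/(7−1) = 20² is the only solution of the Nagell–Ljunggren equation (xⁿ−1)/(x−1) = y^q with n composite. The best previous result was that n has at most three prime factors.

## 1. Introduction

The Nagell–Ljunggren equation is

$$\frac{x^n-1}{x-1}=y^q,\qquad |x|>1,\quad |y|>1,\quad n>2,\quad q\ge2. \tag{1}$$

Its known integer solutions $(x,y,n,q)$ are $(3,\pm11,5,2)$, $(7,\pm20,4,2)$, $(18,7,3,3)$ and $(-19,7,3,3)$. It is conjectured that there are no others.

In Catalan's equation one may assume at once that the exponents are prime. For (1), no reduction to prime $n$ has been known. Let $\Omega(n)$ count the prime factors of $n$ with multiplicity. Bugeaud and Mihăilescu [BuM] proved $\Omega(n)\le4$ for $x>1$. Bennett and Levin [BL] proved $\Omega(n)\le3$ for $x$ of either sign, which is, to my knowledge, the best previous result. We settle the composite case.

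**Theorem A.** *The only solutions of (1) with $n$ composite are $(x,y,n,q)=(7,\pm20,4,2)$.*

The case of prime $n$ remains open, but the proof gives a new bound there. Write $\Phi_p(X)=1+X+\dots+X^{p-1}$.

**Theorem B.** *Let $p\ge5$ and $q\ge3$ be primes, let $\delta\in\{0,1\}$, and let $X,Y$ be integers with*

$$\Phi_p(X)=p^\delta Y^q. \tag{2}$$

*Then $|X|<\max\{10^4,\,10q^{5/4}\}^p$. If $p\le7$, then $|X|<10^{4p}$.*

For fixed $q$, this bounds $\log|X|$ linearly in $p$, whereas Mihăilescu's bound [M2] is quadratic. For example, for $q=5$ the bound from [M2] used in [BL] is $5^{10p^2}$, and Theorem B gives $10^{4p}$. In the diagonal case $p=q\ge17$, Mihăilescu has a better bound than ours; see [BaM, Theorem 2.2].

Theorem B uses only classical algebraic number theory. Theorem A also uses the following result, which collects work of Nagell, Ljunggren, Bugeaud, Mignotte, Roy and Mihăilescu.

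**Proposition 0** ([BL, Proposition 1]). *In any solution of (1) other than the known ones, $q$ is odd, every prime factor of $n$ is at least $5$, $|x|\ge10^4$, and $x$ has a prime factor $\ell\equiv1\pmod q$.*

### Method and credits

We begin with a step that Koutsianas and Tzanakis [KT] use for $x^k+(x+1)^k=y^n$. One splits off a cyclotomic factor and shows that the factors are perfect powers up to primes dividing the exponent. A quotient of factors of total degree zero is then essentially a perfect power very close to 1. We form such quotients from the factors $X-\zeta^a$ of $\Phi_p(X)$, and use Padé approximants where [KT] use linear forms in logarithms.

The $q$-th root of such a quotient is close to a $q$-th root of unity in each complex embedding. These roots of unity are familiar from work on Catalan's equation [BH, M1, BBM]. There they are controlled by the pigeonhole principle, which requires $q$ to be large compared with $p$.

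The main new point is Lemma 4. It uses Galois symmetry to make most of these roots of unity equal to 1, whatever the size of $q$.

The four intervals in Lemma 1 come from the classical Stafford–Vandiver congruences for Bernoulli numbers. Two further devices appear, for $p=q$, in Bartolomé and Mihăilescu [BaM]: showing that a determinant is nonzero by reduction at a prime above $q$, and cancelling local roots of unity with a decomposition group.

## 2. The cyclotomic setting

In §§2–5 we fix a solution of (2) with $|X|\ge2$. We have

$$\tfrac12|X|^{p-1}<\Phi_p(X)<2|X|^{p-1},$$

so $Y>1$. Put

$$g=\frac{p-1}2,\qquad \zeta=e^{2\pi i/p},\qquad K=\mathbb Q(\zeta),\qquad \tilde q=q^{q/(q-1)}.$$

Let $G=\{\sigma_a\}$ be the Galois group of $K$, where $\sigma_a\zeta=\zeta^a$. Let $N$ denote the norm to $\mathbb Q$.

Any two of the ideals $(X-\zeta^a)$ have greatest common divisor dividing $(1-\zeta)$, and $p^2\nmid\Phi_p(X)$. Hence

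$$(X-\zeta)=(1-\zeta)^\delta\mathfrak a^q,\qquad N\mathfrak a=Y,$$

where the conjugates of the ideal $\mathfrak a$ are pairwise coprime.

Let $W\cong\mathbb Z^g$ be the group of functions $t:(\mathbb Z/p)^\times\to\mathbb Z$ with $t(-a)=-t(a)$. The group $G$ acts by $(\sigma_bt)(a)=t(b^{-1}a)$. For $t\in W$ define

$$\|t\|=\sum_{a=1}^g|t(a)|,\qquad \alpha(t)=\prod_{a=1}^{p-1}(X-\zeta^a)^{t(a)},\qquad f_t(z)=\prod_{a=1}^{p-1}(1-\zeta^az)^{t(a)/q}.$$

Here $f_t\in K[[z]]$ is defined by the binomial series. We have $\sigma\alpha(t)=\alpha(\sigma t)$, and applying $\sigma$ to the coefficients of $f_t$ gives $f_{\sigma t}$. Since $\sum_at(a)=0$,

$$f_t(1/X)^q=\alpha(t),\qquad \prod_a(1-\zeta^aX)^{t(a)}\in\langle\zeta\rangle\,\alpha(-t). \tag{3}$$

Suppose $\gamma\in K$ and $\gamma^q\in\langle\zeta\rangle\alpha(t)$. Then all conjugates of $\gamma$ have modulus 1, and

$$(\gamma)=\prod_a\sigma_a(\mathfrak a)^{t(a)}. \tag{4}$$

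In particular, the denominator ideal of $\gamma$ has norm $Y^{\|t\|}$, and $\gamma$ is not a root of unity if $t\ne0$.

Consider the intervals

$$I_1=(0,\tfrac16),\quad I_2=(\tfrac16,\tfrac14),\quad I_3=(\tfrac14,\tfrac13),\quad I_4=(\tfrac13,\tfrac12).$$

Define $u_i\in W$ as follows: for $1\le a\le g$, put $u_i(a^{-1})=1$ if $a/p\in I_i$, and $u_i(a^{-1})=0$ otherwise. Put $w_i=\|u_i\|$. The $u_i$ have disjoint supports, and $\sum w_i=g$. If $p\ge11$, all four $w_i$ are positive.

**Lemma 1.** *We have $\alpha(u_i)\in\langle\zeta\rangle K^{\times q}$ for each $i$. If $q\ne p$, then $\alpha(u_i)\in K^{\times q}$.*

*Proof.* Stickelberger's theorem [W, §6.2] states that, for $c$ prime to $p$, the element

$$\theta_c=\sum_{a=1}^{p-1}\lfloor ca/p\rfloor\sigma_a^{-1}$$

annihilates the class group of $K$. So $\big((X-\zeta)/(1-\zeta)^\delta\big)^{\theta_c}$ is a unit times a $q$-th power. Divide the complex conjugate of this number by the number itself. If $\varepsilon$ is a unit or a conjugate of $1-\zeta$, then $\bar\varepsilon/\varepsilon\in\pm\langle\zeta\rangle$. As $q$ is odd, we obtain

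$$\alpha(t_c)\in\langle\zeta\rangle K^{\times q},\qquad\text{where } t_c(a^{-1})=c-1-2\lfloor ca/p\rfloor.$$

In terms of $u_1,\dots,u_4$,

$$t_2=(1,1,1,1),\quad t_3=(2,2,2,0),\quad t_4=(3,3,1,1),\quad t_6=(5,3,3,1).$$

These four vectors span $\mathbb F_q^4$, which proves the first claim. If $q\ne p$, then $\zeta$ is a $q$-th power in $K$. ∎

## 3. A Padé inequality

**Lemma 2.** *Let $t\in W\setminus qW$, and write $f_t=\sum a_kz^k$. For every $D\ge1$,*

$$\Delta_D:=\det(a_{k-i})_{D\le k<2D,\ 0\le i<D}\ne0.$$

*Proof.* Put $c_k=\sum_at(a)\zeta^{ak}$, so that $f_t'/f_t=-q^{-1}\sum_{k\ge1}c_kz^{k-1}$. Each $c_k$ is either zero or a conjugate of $c_1$. Also $c_1\notin q\mathbb Z[\zeta]$, because $\zeta,\dots,\zeta^{p-1}$ is an integral basis.

Among the valuations $v$ of $K$ above $q$, choose one with $v(c_1)$ minimal. Then $v(c_k)\ge v(c_1)$ for all $k$, and $\lambda=-q/c_1$ satisfies $v(\lambda)>0$. The series $F(z)=f_t(\lambda z)$ therefore satisfies

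$$F'/F=1+\sum_{j\ge1}d_jz^j,\qquad v(d_j)>0.$$

Write $F=\sum b_kz^k/k!$. Then $b_0=1$ and

$$b_{k+1}=b_k+\sum_{j=1}^k\frac{k!}{(k-j)!}\,d_jb_{k-j}.$$

By induction, every $b_k$ is $v$-integral with residue 1. Now

$$a_{k-i}=\frac{\lambda^{-k}}{k!}\cdot\lambda^ii!\cdot\binom ki b_{k-i}.$$

So $\Delta_D$ is a nonzero multiple of $\det\big(\binom kib_{k-i}\big)$. The residue of this determinant is $\det\binom ki$, which equals 1 because $k$ runs through $D$ consecutive integers. ∎

**Proposition 3.** *Let $0\ne t\in W$, $\gamma\in K$, $\|t\|/q\le h\le g$ and $\mu>0$. Assume one of the following.*

*(a) $\gamma^q=\alpha(t)$, and $\sigma\gamma=f_{\sigma t}(1/X)$ for at least $\mu(p-1)$ elements $\sigma\in G$.*

*(b) There are a prime $\ell\ne q$ and a power $\ell^d\ge|X|^\mu$ dividing $X$ such that $\gamma=f_t(X)$ in every completion of $K$ above $\ell$.*

*For an integer $E\ge0$, let $\mathrm I(E)$ be the inequality*

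$$|X|^{\mu(2E+1)-E-h}\le\tilde q^{\,E(E+1)}\,2^{1+(E+1)(E+1+2h)}.$$

*Then $\mathrm I(0)$ holds, that is, $|X|^{\mu-h}\le2^{2+2h}$. If $t\notin qW$, then for every $D\ge0$ at least one of $\mathrm I(D)$ and $\mathrm I(D+1)$ holds.*

*Proof.* Write $f=f_t=\sum a_kz^k$, with $a_k=0$ for $k<0$. For $b\in\mathbb Z$, the number $\binom{b/q}{k}$ lies in $\mathbb Z[1/q]$ and has $q$-adic valuation at least $-kq/(q-1)$. So $\tilde q^ka_k$ is an algebraic integer. Every conjugate of $f$ is majorized coefficientwise by $(1-z)^{-2h}$, so

$$\sum_k|\sigma a_k|\,2^{-k}\le4^h\qquad(\sigma\in G). \tag{5}$$

*The approximants.* Consider the square matrix with columns indexed by $i=0,\dots,E$, whose rows are $(a_{k-i})_i$ for $k=E+1,\dots,2E$, followed by $(z^i)_i$. Let $Q_E(z)$ be its determinant. The coefficient of $z^k$ in $Q_Ef$ is the same determinant with last row $(a_{k-i})_i$. Hence

$$Q_Ef=P_E+R_E,\qquad \deg P_E\le E,\qquad R_E=\Delta_{E+1}z^{2E+1}+O(z^{2E+2}).$$

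Expand these determinants. The coefficient of $z^k$ in $Q_Ef$ is a signed sum of products $a_{j_1}\cdots a_{j_{E+1}}$ with $j_1+\dots+j_{E+1}=E^2+k$, and no ordered tuple of indices occurs twice. The same holds for $Q_E$, with $E$ factors. This gives two facts.

* The coefficients of $\tilde q^{E(E+1)}P_E$ and $\tilde q^{E(E+1)}Q_E$ are algebraic integers. The coefficients of $R_E$ are integral away from $q$.
* If $\sum e_kz^k$ is a conjugate of $Q_E$ or of $Q_Ef$, then by (5)

$$\sum_k|e_k|\,2^{-k}\le B:=2^{E^2}4^{h(E+1)}. \tag{6}$$

Define

$$L_E=\begin{cases}X^E\big(Q_E(1/X)\gamma-P_E(1/X)\big)&\text{in case (a)},\\ Q_E(X)\gamma-P_E(X)&\text{in case (b)}.\end{cases}$$

*Nonvanishing.* By (3) and (4), $L_0=\gamma-1\ne0$. Next, the polynomial

$$P_{D+1}Q_D-P_DQ_{D+1}=Q_{D+1}R_D-Q_DR_{D+1}$$

has degree at most $2D+1$. Since $Q_{D+1}(0)=\pm\Delta_{D+1}$, it equals $\pm\Delta_{D+1}^2z^{2D+1}$. If $t\notin qW$, Lemma 2 shows that $L_D$ and $L_{D+1}$ cannot both vanish. It remains to show that $L_E\ne0$ implies $\mathrm I(E)$.

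*Norm estimates.* In both cases the denominator ideal of $\gamma$ has norm

$$Y^{\|t\|}\le\Phi_p(X)^h\le(2|X|^h)^{p-1}.$$

Put $A=2|X|^h\tilde q^{E(E+1)}$.

In case (a), the bounds on denominators give $|NL_E|^{1/(p-1)}\ge A^{-1}$. For each $\sigma$ we have $\sigma\gamma=\eta f_{\sigma t}(1/X)$ with $\eta^q=1$, and so

$$\sigma L_E=X^E\big((\eta-1)P_E^\sigma(1/X)+\eta R_E^\sigma(1/X)\big).$$

By (6), this has modulus at most $2B|X|^E$. When $\eta=1$, it has modulus at most $B|X|^E(2/|X|)^{2E+1}$. Therefore

$$A^{-1}\le2^{2E+1}B\,|X|^{E-\mu(2E+1)}, \tag{7}$$

which is $\mathrm I(E)$.

In case (b), $L_E=R_E(X)$ in every completion above $\ell$, so $L_E$ is divisible there by $\ell^{d(2E+1)}$. Hence $|NL_E|^{1/(p-1)}\ge|X|^{\mu(2E+1)}A^{-1}$. By (6), $|\sigma L_E|\le2B(2|X|)^E$ for all $\sigma$. This gives (7) again. ∎

## 4. Prescribing the roots of unity

Let $\Gamma$ be the group of pairs $(t,\gamma)\in W\times K^\times$ with $\gamma^q=\alpha(t)$, and put $V=W/qW$. To each pair attach the function $\xi=\xi(t,\gamma)$ defined by

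$$\sigma_a^{-1}\gamma=e^{2\pi i\xi(a)/q}\,f_{\sigma_a^{-1}t}(1/X),\qquad \xi(a)\in\mathbb F_q.$$

Complex conjugation shows that $\xi(-a)=-\xi(a)$, so $\xi\in V$. The map $\xi:\Gamma\to V$ is a homomorphism. It commutes with $G$, because $\sigma_a^{-1}\sigma_b=\sigma_{b^{-1}a}^{-1}$. It vanishes on the subgroup

$$\Gamma_0=\{(qs,\alpha(s)):s\in W\}.$$

Let $\mu(t,\gamma)$ be the proportion of residues $a$ with $\xi(a)=0$. Hypothesis (a) of Proposition 3 says that $\mu(t,\gamma)\ge\mu$.

**Lemma 4.** *If $0<w_i<g$, there is $(t,\gamma)\in\Gamma$ with $t\notin qW$ and $\mu(t,\gamma)\ge1-w_i/g$.*

*Proof.* Put $M=\Gamma/\Gamma_0$. We have two $\mathbb F_q[G]$-linear maps $M\to V$, namely $\xi$ and $\pi(t,\gamma)=t\bmod q$. The kernel of $\pi$ is the group of $q$-th roots of unity in $K$. For a nontrivial element of this kernel, the function $\xi$ vanishes nowhere. The function $u_i$ is nonzero and vanishes somewhere. It therefore suffices to find a nonzero element of $M$ with $\xi=0$ or $\xi=u_i$.

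If $\xi$ is not injective on $M$, we are done. So assume that $\xi(M)\cong M$. We show that $u_i\in\xi(M)$.

Let $T$ act as a generator of $G$. Then $V\cong\mathbb F_q[T]/(T^g+1)$. A submodule of this module is determined by its annihilator. Thus *isomorphic submodules of $V$ are equal*.

If $q\ne p$, then $\pi$ is injective, so $\xi(M)=\pi(M)$. This contains $u_i$ by Lemma 1.

If $q=p$, then $V$ is a direct sum of pairwise nonisomorphic one-dimensional modules. Let $C\subset V$ consist of the classes $t$ with $\alpha(t)\in\langle\zeta\rangle K^{\times p}$. There are exact sequences of $G$-modules

$$0\to\langle\zeta\rangle\to M\to\pi(M)\to0,$$

$$0\to\pi(M)\to C\to\langle\zeta\rangle K^{\times p}/K^{\times p}\cong\langle\zeta\rangle.$$

So every simple constituent of $C$ occurs in $M\cong\xi(M)$. Hence $C\subset\xi(M)$, and $u_i\in C$ by Lemma 1. ∎

**Corollary 5.** *Put $\kappa_5=1/2$, $\kappa_7=2/3$, $\kappa_{11}=4/5$, and $\kappa_p=9/11$ for $p\ge13$. There is $(t,\gamma)\in\Gamma$ with $t\notin qW$, $\mu(t,\gamma)\ge\kappa_p$ and*

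$$\|t\|\le g(q+1)/4. \tag{8}$$

*If $q>g!$, we may also require*

$$\|t\|\le(g!\,q^{g-1})^{1/g}. \tag{9}$$

*Proof.* For $p=5,7,11$, some $w_i$ equals 1. For $p\ge13$, both $w_2$ and $w_3$ are positive and $w_2+w_3\le(p+1)/6$. So one of them, say $w$, is at most $(p+1)/12$. If $p\le19$, then $w=1$ and $w/g\le1/6$. If $p\ge23$, then $w/g\le(p+1)/(6(p-1))\le2/11$. Lemma 4 thus gives $(t_0,\gamma_0)$ with $t_0\notin qW$ and $\mu(t_0,\gamma_0)\ge\kappa_p$.

Every pair $(jt_0+qs,\gamma_0^j\alpha(s))$ has $\mu\ge\kappa_p$ as well. Choose $t$ with $\|t\|$ minimal in $(\mathbb Zt_0+qW)\setminus qW$.

The least absolute residues of $1,\dots,q-1$ modulo $q$ have mean modulus $(q+1)/4$. Averaging over $j=1,\dots,q-1$ gives (8).

The lattice $\mathbb Zt_0+qW$ has covolume $q^{g-1}$. By Minkowski's theorem it contains a nonzero vector satisfying (9). If $q>g!$, this vector has norm less than $q$, so it is not in $qW$. ∎

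## 5. Proof of Theorem B

Except for $(p,q)=(5,3)$ and $(5,5)$, we apply Proposition 3(a) to the pair of Corollary 5, with $\mu=\kappa_p$. Write

$$e=\mu(2E+1)-E-h.$$

We use two elementary bounds: $\tilde q<1.06q$ for $q\ge83$, and $\tilde q^{1+1/q}<100$ for $3\le q\le79$.

### The case p ≥ 13

By (8), we may take $h=g(q+1)/(4q)$, which exceeds $3/2$. Put

$$k=h-\tfrac12,\qquad \nu=\tfrac7{11},\qquad r=E+\tfrac12,$$

so that $e=\nu r-k$. Let $D$ be the least integer with $\nu(D+\frac12)\ge2k$. For $E\in\{D,D+1\}$ we have $k\le e<k+2$ and $r\ge7/2$. Hence

$$\frac{\nu^2r^2}{e}=4k+\frac{(e-k)^2}{e}<4k+2=4h.$$

Since $2h\le\nu r+1$ and $r\ge7/2$, we also have

$$1+(E+1)(E+1+2h)\le1+(r+\tfrac12)(\tfrac{18}{11}r+\tfrac32)<2.45\,r^2.$$

So $\mathrm I(E)$ gives $|X|^e<(5.5\tilde q)^{r^2}$, and therefore

$$|X|^{1/p}<(5.5\tilde q)^{\frac{121}{98}(1+1/q)}.$$

If $q\ge83$, the exponent is less than $5/4$, and the right side is less than $(5.83q)^{5/4}<10q^{5/4}$. If $q\le79$, then $(5.5\tilde q)^{1+1/q}<1000$, and the right side is less than $10^4$.

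### The case p = 11

Take $h=5/3$ and $E\in\{3,4\}$. Then $e=14/15$ or $23/15$ respectively. In both cases $\mathrm I(E)$ gives $|X|<2^{33}\tilde q^{13.2}$. So

$$|X|^{1/11}<8\tilde q^{6/5}<\max\{10^4,10q^{5/4}\}.$$

### The case p = 7, and the case p = 5 with q ≥ 7

In the table, the value of $h$ is justified by (8) or (9), together with the fact that $\|t\|$ is an integer. The last column follows from $\mathrm I(E)$ for each listed $E$.

| $p$ | $q$ | $h$ | $E$ | bound for $\log_2\tilde q$ | bound for $\log_2\lvert X\rvert$ |
|---|---|---|---|---|---|
| 7 | 3 | 1 | 2, 3 | 2.38 | 91 |
| 7 | 5, 7 | 6/7 | 2, 3 | 3.28 | 79 |
| 7 | 11 to 23 | 10/13 | 1, 2 | 4.73 | 77 |
| 7 | ≥ 29 | 3/5 | 0 | not needed | 48 |
| 5 | ≥ 7 | 3/7 | 0 | not needed | 40 |

Since $10^{28}>2^{93}$ and $10^{20}>2^{66}$, each row gives $|X|<10^{4p}$.

In the two remaining cases $p=5$. We assume $|X|\ge10^{20}$ and derive a contradiction.

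### The case (p, q) = (5, 3)

Lemma 1, applied to $u_2$, gives $\gamma\in K$ with $\gamma^3=(X-\zeta)/(X-\zeta^{-1})$. Here $\|u_2\|=1$. If $\mu(u_2,\gamma)\ge1/2$, then $\mathrm I(0)$ with $h=1/3$ gives $|X|\le2^{16}$.

Otherwise $\mu(u_2,\gamma)=0$. Every conjugate of $\gamma$ is then within $1/|X|$ of a primitive cube root of unity, so $|\sigma\gamma-1|>1$. The nonzero number

$$\beta=\gamma^2+\gamma+1=\frac{\gamma^3-1}{\gamma-1}$$

has all conjugates of modulus less than $4/|X|$. By (4), $|N\beta|\ge Y^{-2}\ge(2X^4)^{-2/3}$. So $|X|^{4/3}\le256\cdot2^{2/3}$, a contradiction.

### The case (p, q) = (5, 5)

Take a pair from Corollary 5. After conjugating it and taking a multiple, we may assume $t(1)\equiv1\pmod5$. Taking further multiples modulo $\Gamma_0$, we obtain pairs $(s_j,\gamma_j)\in\Gamma$ for $-2\le j\le2$ with

$$s_j(1)=j,\qquad |s_j(2)|\le2.$$

Put $c_j=\sum_as_j(a)\zeta^a$. Its conjugates have modulus at most 8. The series $f_{\sigma s_j}$ are majorized by $(1-z)^{-2}$. So for $\sigma\in\{\sigma_1,\sigma_2\}$ there are $\eta_{\sigma j}\in\langle\zeta\rangle$ with

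$$\Big|\sigma\Big(\gamma_j-\eta_{\sigma j}\Big(1-\frac{c_j}{5X}\Big)\Big)\Big|\le\frac4{X^2}.$$

Consider the four linear equations

$$\sum_jA_j\eta_{\sigma j}=0,\qquad \sum_jA_j\eta_{\sigma j}c_j=0\qquad(\sigma=\sigma_1,\sigma_2)$$

in five unknowns. By Cramer's rule and Hadamard's inequality, they have a nonzero solution in $\mathbb Z[\zeta]$ whose conjugates all have modulus at most $2^2\cdot16^2=1024$. All conjugates of $\beta=\sum A_j\gamma_j$ then have modulus at most $20480/X^2$.

If $\beta\ne0$, then (4) gives $|N\beta|\ge Y^{-8}\ge(2X^4)^{-8/5}$. So $|X|^{2/5}\le2^{2/5}\cdot20480$, which is false.

If $\beta=0$, let $j$ be minimal with $A_j\ne0$. At each prime dividing $\mathfrak a$, the valuation of $\gamma_i$ is $i$ times that of $\mathfrak a$. Hence $\mathfrak a\mid A_j$, and $Y\le1024^4<10^{13}$. But $Y^5>X^4/10\ge10^{79}$, a contradiction.

This proves Theorem B. ∎

## 6. Proof of Theorem A

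Suppose that (1) has a solution with $n$ composite, other than $(7,\pm20,4,2)$. Then Proposition 0 applies. Replacing $q$ by a prime factor, we may assume that $q$ is an odd prime. Fix a prime $\ell\mid x$ with $\ell\equiv1\pmod q$. Then $|x|\ge\ell>2q$.

### Step 1. Splitting off a factor

Let $s$ be any prime factor of $n$, and put $X=x^{n/s}$. Then

$$y^q=\Phi_s(X)\cdot\frac{X-1}{x-1}.$$

Since $\Phi_s(X)\equiv s\pmod{X-1}$, the greatest common divisor of the two factors divides $s$. Also $s^2\nmid\Phi_s(X)$. Hence

$$\Phi_s(x^{n/s})=s^\delta Y^q\qquad\text{for some }\delta\in\{0,1\}\text{ and }Y\in\mathbb Z. \tag{10}$$

Write $n=pm$, where $p$ is the least prime factor of $n$. Then $m\ge p\ge5$, so $|x|^m\ge10^{4p}$. Theorem B, applied to (10) with $s=p$, shows that $p\ge11$ and $|x|^m<(10q^{5/4})^p$. In particular,

$$10^4\le|x|<10q^{5/4},\qquad q>250. \tag{11}$$

For $q>250$ we have $10q^{5/4}<(2q)^{3/2}<\ell^{3/2}$. It follows that

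$$\ell>|x|^{2/3},\qquad m<3p/2. \tag{12}$$

Every prime factor of $m$ is at least $p$, so $m$ is prime.

### Step 2. If s ∈ {p, m} and s ≠ q, then ℓ ≡ 1 (mod s)

We use §§2–3 for equation (10), with $s$ in place of $p$. Put $d=n/s$ and $X=x^d$. By (12), $s<2d$.

Suppose that $\ell\not\equiv1\pmod s$. Then $\ell$ does not split completely in $K=\mathbb Q(\zeta_s)$. Choose $\tau\ne1$ in its decomposition group. This group is the same for all primes above $\ell$, because $G$ is abelian.

Put $u=u_1+u_2+u_3+u_4$, a function with values $\pm1$. By Lemma 1 and (3), there is $\gamma_0\in K$ with

$$\gamma_0^q=\prod_a(1-\zeta^aX)^{u(a)}.$$

In a completion of $K$ above $\ell$, the series $f_u(X)$ converges, and $\gamma_0=\eta f_u(X)$ with $\eta^q=1$. Since $\ell\equiv1\pmod q$, the root of unity $\eta$ lies in $\mathbb Q_\ell$. It is therefore fixed by the continuous extension of $\tau$. Put

$$\gamma=\tau\gamma_0/\gamma_0,\qquad t=\tau u-u.$$

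Then $\gamma=f_t(X)$ in every completion above $\ell$.

We claim that $t\ne0$. If $\sigma_bu=u$, then multiplication by $b^{-1}$ permutes the residues $1,\dots,(s-1)/2$. Their sum is nonzero modulo $s$, so $b\equiv1$. This proves the claim.

The values of $t$ lie in $\{0,\pm2\}$. Hence $t\notin qW$, and

$$h:=\|t\|/q<s/q<d/125.$$

By (12), Proposition 3(b) applies with $\mu=2/3$.

If $h\le1/2$, then $\mathrm I(0)$ gives $|X|^{1/6}\le8$, which is false.

If $h>1/2$, take $D=\lceil6h\rceil$. For $E\in\{D,D+1\}$,

$$\tfrac23(2E+1)-E-h\ge\frac{E+1}6,\qquad 1+(E+1)(E+1+2h)\le2(E+1)^2.$$

So $\mathrm I(E)$ gives $|X|\le(4\tilde q)^{6(E+1)}$. But

$$6(E+1)<36h+18<72h<0.6\,d,\qquad 4\tilde q<8q<4|x|<|x|^{3/2}.$$

Hence $|X|<|x|^{0.9d}$, a contradiction. This proves that $\ell\equiv1\pmod s$.

It follows that $\ell\equiv1\pmod{2sq}$, so $2sq<|x|$. By (11),

$$s<5q^{1/4}\qquad\text{whenever } s\in\{p,m\}\text{ and } s\ne q. \tag{13}$$

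### Step 3. The case q = p

If $m>p$, then (13) gives $q<m<5q^{1/4}$, contradicting $q>250$. So $n=p^2$, and

$$y^p=\Phi_p(x)\,\Phi_p(x^p).$$

The two factors have the same $p$-adic valuation $\delta\in\{0,1\}$. Since $p\mid2\delta$, we have $\delta=0$. Thus $\Phi_p(x^p)=Y^p$ with $Y>0$. Put $Z=x^{p-1}>0$. Then

$$0<|Y^p-Z^p|=\big|1+x^p+\dots+x^{p(p-2)}\big|<2|x|^{p(p-2)}\le Z^{p-1}.$$

This is impossible for distinct positive integers $Y$ and $Z$.

### Step 4. The case q ≠ p

Now $p<5q^{1/4}$ by (13), so $q$ is large enough for a pigeonhole argument. We use (10) with $s=p$ and $X=x^m$.

By Lemma 1 there are pairs $(u_i,\gamma_i)\in\Gamma$ for $i=1,\dots,4$. For $c\in\mathbb Z^4$ put

$$t=\sum c_iu_i,\qquad \gamma=\prod\gamma_i^{c_i}.$$

Then $\|t\|=\sum w_i|c_i|$, and all $w_i$ are positive because $p\ge11$.

The condition $\xi(t,\gamma)(1)=0$ defines a sublattice of $\mathbb Z^4$ of index at most $q$. The body $\sum w_i|c_i|\le R$ has volume $16R^4/(24\prod w_i)$, and $\prod w_i\le(g/4)^4$. Minkowski's theorem therefore gives a pair with

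$$t\ne0,\qquad \mu(t,\gamma)\ge\frac1g,\qquad h:=\frac{\|t\|}q\le\frac{(24q)^{1/4}g}{4q}.$$

Since $g^2<p^2/4<6.25\,q^{1/2}$ and $q>250$,

$$gh<3.46\,q^{-1/4}<0.88.$$

As $g\ge5$, we have $h<1/2$. So $\mathrm I(0)$ gives $|X|^{0.12/g}<8$. But $|X|\ge10^{4p}>10^{8g}$, so

$$|X|^{0.12/g}>10^{0.96}>9.$$

This contradiction proves Theorem A. ∎
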